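\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Xf}{X_{\mathrm{fin}}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title[Radon stationary measures on nilpotent covers]{Radon stationary measures for Zariski-dense random walks on nilpotent covers}
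\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a non-compact simple Lie group, $X_0$ a compact arithmetic quotient of $G$ and $X$ a regular cover of $X_0$ with virtually nilpotent deck group. Given a finitely supported Zariski-dense probability measure $\mu$ on $G$ with algebraic entries, we prove that every $\mu$-stationary Radon measure on $X$ is a multiple of the Haar measure plus an atomic measure lying over finite orbits. No recurrence of the walk and no growth condition on the measure is assumed. In particular, the result covers $\Z^d$-covers for every $d$. In rank one, the conclusion fails for all deck groups of exponential growth. The proof combines a theorem of B\'enard--He on the base with an exchange argument near finite orbits and the theory of horospherical measures.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a real Lie group, $\Lambda<G$ a discrete subgroup and $\mu$ a probability measure on $G$. The random walk defined by $\mu$ on $X=G/\Lambda$ is governed by its stationary measures, that is, the measures $\nu$ with $\int g_*\nu\,d\mu(g)=\nu$. Stationary \emph{probability} measures are well understood. If $G$ is simple, $\Lambda$ is a lattice and $\mu$ is compactly supported and Zariski-dense, Benoist--Quint \cite{BQ1} proved that the Haar measure is the only non-atomic one. The torus was treated by Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM}, and wide extensions were obtained in \cite{BQ2,EL}.

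When $X$ has infinite volume, these results do not see the Haar measure, and the natural objects are stationary \emph{Radon} measures. Regular covers of compact quotients are the first spaces on which to study them, and two neighbouring theories are available there. For Brownian motion, Lyons--Sullivan \cite{LS} showed that positive harmonic functions on nilpotent covers are constant. For horospherical flows, invariant Radon measures on covers were constructed by Babillot--Ledrappier \cite{BL} and classified by Sarig \cite{Sar}, Ledrappier--Sarig \cite{LeSa}, Ledrappier \cite{Led}, Oh--Pan \cite{OP} and Landesberg--Lindenstrauss \cite{LL}. A finitely supported walk has neither the smoothing of the first theory nor the unipotent invariance of the second.

The classification problem for such walks in infinite volume was taken up by B\'enard \cite{Ben1}, who solved it for centred walks on $\mathbb{T}^d\times\R$ by adapting the drift argument of Benoist--Quint. His proof relies on recurrence. He points out that it adapts to products of a finite-volume space with $\R^k$ for $k\leq2$, and that transience is an obstacle for $k\geq3$. On covers, the drift and the recurrence of the walk are studied in \cite{Ben2,Ben3}. In particular, the walk on a $\Z^d$-cover of a compact quotient is transient for $d\geq3$. We are not aware of an earlier classification of Radon stationary measures for finitely supported Zariski-dense walks on an infinite cover of a compact quotient of a simple group. In this article we obtain one for all nilpotent covers, in the arithmetic setting.

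\begin{center}
$*\quad*\quad*$
\end{center}

The following notation is kept throughout. Let $G$ be a non-compact connected linear Lie group with simple Lie algebra $\g$, and let $\Lambda_0<G$ be a cocompact arithmetic lattice. Let $\Lambda$ be a normal subgroup of $\Lambda_0$. We write
\[
X=G/\Lambda,\qquad X_0=G/\Lambda_0,\qquad D=\Lambda_0/\Lambda,
\]
and $\pi:X\to X_0$ for the covering map. We denote by $m_0$ the Haar probability measure on $X_0$ and by $m_X$ its lift to $X$.

Let $\mu$ be a finitely supported probability measure on $G$ and $\Gamma$ the group generated by its support. We suppose that $\Gamma$ is Zariski-dense and that $\mu$ is \emph{algebraic}: both $\Ad\Gamma$ and $\Ad\Lambda_0$ have algebraic entries in some basis of $\g$. Finally, let
\[
\Xf=\{x\in X:\ \Gamma\pi(x)\text{ is finite}\}.
\]
This set is countable, see \eqref{eq.count}.

\begin{theorem}[Measure classification]\label{thm.main}
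Suppose that $D$ is virtually nilpotent. Then every $\mu$-stationary Radon measure on $X$ is the sum of a multiple of $m_X$ and a $\mu$-stationary measure carried by $\Xf$. In particular, the only non-atomic ones are the multiples of $m_X$.
\end{theorem}

\begin{corollary}[Uniqueness and stiffness]\label{cor.stiff}
Suppose that $D$ is virtually nilpotent.
\begin{enumerate}
\item If $\Gamma$ has no finite orbit on $X_0$, then $m_X$ is the unique $\mu$-stationary Radon measure up to a scalar.
\item If $\mu$ is symmetric, then every $\mu$-stationary Radon measure is $\Gamma$-invariant. It is a combination of $m_X$ and of counting measures on $\Gamma$-orbits in $\Xf$.
\end{enumerate}
\end{corollary}

\begin{example}
Let $\Lambda_0<\mathrm{PSL}_2(\R)$ be an arithmetic surface group of genus $g\geq2$ and $\Lambda$ a term of its lower central series. The commutator subgroup gives $D=\Z^{2g}$, so the walk is already transient there. If the trace of some element of $\Ad\Gamma$ is not an algebraic integer, then no power of this element is conjugate into $\Lambda_0$, and Corollary \ref{cor.stiff}(1) applies.
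\end{example}

Some condition on the deck group is necessary. The next statement is a short consequence of a theorem of Polymerakis \cite{Pol}.

\begin{proposition}[Exponential growth]\label{prop.sharp}
Suppose that $G$ has rank one and $\Lambda_0$ is torsion-free. If $D$ has exponential growth, then $X$ carries a non-atomic $\mu$-stationary Radon measure which is not a multiple of $m_X$. Hence, if $D$ is linear or solvable, the conclusion of Theorem \ref{thm.main} holds if and only if $D$ is virtually nilpotent.
\end{proposition}

\begin{remark}
Arithmeticity of $\Lambda_0$ and algebraicity of $\mu$ are used only through the equidistribution theorem of B\'enard--He on $X_0$ (Theorem \ref{thm.BH}). We do not remove these hypotheses. We also do not treat non-uniform lattices or deck groups of intermediate growth.
\end{remark}

\subsection{Ideas of proofs}
Let $\nu$ be a stationary Radon measure with $\nu(\Xf)=0$. A priori, $\nu$ may be singular and grow arbitrarily fast. Most of the work goes into showing that its growth is subexponential.

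\smallskip
\textbullet\ \textbf{Growth away from finite orbits: transport.} A martingale approximation shows that the walk can advance by $t^2$ in any prescribed abelian direction with probability at least $t^{-8}$. Concatenating such moves brings mass back from distance $n$ at a cost $e^{-\eps n}$. This bounds $\nu$ outside a neighbourhood of finitely many finite orbits.

\smallskip
\textbullet\ \textbf{Growth near finite orbits: exchange argument.} Mass could still travel in from infinity along the preimage of a finite orbit, while moving away from it. To exclude this, we find two words that act identically on this preimage but have very different norms. Exchanging them inside a long random word keeps the endpoint in the cover and changes the probability by a bounded factor, but it pushes the mass much closer to the orbit. Such mass would therefore create an atom. Exchanging letters is classical in Choquet--Deny theory. Ratios of matrix coefficients like those in Lemma \ref{lem.words} are used to move a stationary measure along a diagonal direction in \cite{GLS}.

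\smallskip
\textbullet\ \textbf{Classification: almost orthogonality.} Random translates of a horospherical coboundary $f-uf$ are almost orthogonal in $L^2(X)$, by the Mautner phenomenon. Such coboundaries are used to produce unipotent invariance, for instance, in \cite{CE}. The gain is exponential, so it beats the growth of $\nu$ and shows that $\nu$ is an average of horospherically invariant measures. We conclude with the theorems of Ledrappier and Lyons--Sullivan.

\smallskip
Section \ref{sec.prelim} collects the tools on the base $X_0$. The growth estimates are proved in Section \ref{sec.growth}, and the results stated above in Section \ref{sec.class}.

\section{Preliminaries: Random matrix products, finite orbits and equidistribution}\label{sec.prelim}

We first reduce Theorem \ref{thm.main} to a convenient setting (\S\ref{sub.setting}). We then record two estimates on random matrix products (\S\ref{sub.matrix}) and the form of equidistribution that we need (\S\ref{sub.base}).

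\subsection{The setting and first reductions}\label{sub.setting}
If $D$ is finite, Theorem \ref{thm.main} is the theorem of \cite{BQ1}. So suppose that $D$ is infinite and virtually nilpotent. Then $G$ does not have property (T), and therefore has rank one.

Replacing $\mu$ by $\frac12(\mu+\delta_e)$ does not change the stationary measures, so we assume $e\in\supp\mu$. We may also replace $\Lambda_0$ by a finite index subgroup $\Lambda_0'$ and $\Lambda$ by $\Lambda\cap\Lambda_0'$, since stationary measures lift to finite covers. We thus assume that $\Lambda_0$ is torsion-free and that $D$ is torsion-free and nilpotent. As $\Xf$ is $\Gamma$-invariant, the restrictions of a stationary measure to $\Xf$ and to its complement are stationary. It remains to prove that a stationary Radon measure $\nu$ with $\nu(\Xf)=0$ is a multiple of $m_X$.

Let $K$ be a maximal compact subgroup and $A=\{a_t\}$ a compatible split torus, with centralizer $M$ in $K$. Let $U$ be the horospherical subgroup with $a_{-t}ua_t\to e$ as $t\to+\infty$, and $U^-$ the opposite one. We normalize so that the simple root takes the value $e^t$ at $a_t$ and $t\mapsto a_tK$ is a unit speed geodesic in $G/K$. The curvature of $G/K$ is then at most $-1$.

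We endow $\g$ with an $\Ad K$-invariant scalar product for which $\Ad a_t$ is symmetric, and write $\|g\|$ for the norm of $\Ad g$. Thus $\|g\|=\|g^{-1}\|$, and $\log\|a_t\|$ is proportional to $|t|$. We use the associated right-invariant metric on $G$ and the quotient metrics on $X$ and $X_0$. The group $D$ acts on $X$ on the right by isometries commuting with $G$. An element $g\in G$ is $\|g\|$-Lipschitz and moves points by at most $d(g,e)$. We fix an integer $L$ with
\[
d(g,e)\leq L\quad\text{and}\quad\|g\|\leq e^L\qquad(g\in\supp\mu).
\]
Let $B_n$ be the closed ball of radius $n$ about a base point $o\in X$. Its volume grows polynomially.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_n\cdots g_1$. A \emph{word} is a finite sequence in $\supp\mu$, and we denote its product by the same symbol. We write $Pf(x)=\E f(g_1x)$ on both $X$ and $X_0$, so stationarity means $\nu(Pf)=\nu(f)$. The norm $\|f\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant. The letters $C,c$ denote positive constants that may change from line to line.

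\subsection{Random matrix products}\label{sub.matrix}
By \cite[Lemma 4.2]{EM}, there are $\alpha\in(0,1]$ and $\kappa>0$ such that
\begin{equation}\label{eq.expand}
\E\,|\Ad(w_n)v|^{-\alpha}\leq Ce^{-\kappa n}|v|^{-\alpha}\qquad(v\in\g\setminus\{0\},\ n\geq0).
\end{equation}
The following non-concentration property is also standard. We include a proof.

\begin{lemma}\label{lem.coeff}
There are $j_0\geq1$ and $c_0>0$ such that for all unit vectors $v,\varphi\in\g$,
\[
\Prob\big(|\langle\varphi,\Ad(w_{j_0})v\rangle|\geq c_0\big)\geq 9/10 .
\]
\end{lemma}

\begin{proof}
Let $p_k(j)$ be the supremum of $\Prob(\Ad(w_j)v\in V)$ over $v\neq0$ and subspaces $V$ of dimension $k$. It decreases in $j$ to a limit $p_k$, and $p_0=0$. Suppose that $p_{k-1}=0<p_k$ for some $k<\dim\g$, and fix an integer $\ell>1/p_k$. No $k$-dimensional subspace has a finite $\Gamma$-orbit. By compactness, and since $e\in\supp\mu$, there is $i$ such that every such subspace has at least $\ell$ distinct preimages under words of length $i$.

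For each $j$, choose $v,V$ with $\Prob(\Ad(w_{i+j})v\in V)\geq p_k-1/j$. This probability is an average, with fixed positive weights, of the numbers $\Prob(\Ad(w_j)v\in\Ad(g)^{-1}V)$, where $g$ runs over words of length $i$. Each is at most $p_k+o(1)$, so each equals $p_k+o(1)$. Two distinct preimages meet in dimension less than $k$, so the corresponding events overlap with probability $o(1)$. Hence $\ell p_k\leq1$, a contradiction.

Choose $j_0$ with $p_{\dim\g-1}(j_0)\leq1/10$. The existence of $c_0$ follows by compactness of the unit sphere.
\end{proof}

\subsection{Finite orbits and equidistribution on the base}\label{sub.base}
Nearby points of $X_0$ differ by $\exp v$ with $|v|$ comparable to their distance, and $g\exp(v)x=\exp(\Ad(g)v)gx$. So, applying \eqref{eq.expand} for one large $n$ and iterating as in \cite{EM,BQ1}, we get
\begin{equation}\label{eq.twopoint}
\E\,d(w_nx,w_ny)^{-\alpha}\leq Ce^{-cn}d(x,y)^{-\alpha}+C\qquad(x\neq y\in X_0).
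\end{equation}
Let $W_R\subset X_0$ be the set of points whose $\Gamma$-orbit has at most $R$ elements. For distinct $x,y\in W_R$, average \eqref{eq.twopoint} over the orbit of the pair $(x,y)$ and let $n\to\infty$. This gives $d(x,y)^{-\alpha}\leq CR^2$, and consequently
\begin{equation}\label{eq.count}
\#W_R\leq CR^{2\dim G/\alpha}.
\end{equation}

\begin{theorem}[{B\'enard--He \cite[Theorem 1.3]{BH}}]\label{thm.BH}
There is $A_0>1$ such that for all $x\in X_0$, $R\geq2$ and Lipschitz functions $f$ on $X_0$,
\[
|P^nf(x)-m_0(f)|\leq R^{-1}\|f\|_{\Lip}
\]
as soon as $n\geq A_0\log R+A_0\max\{|\log d(x,W_{R^{A_0}})|,\ d(x,\pi o)\}$. The first term in the maximum is omitted if $W_{R^{A_0}}$ is empty.
\end{theorem}

For $t\geq1$, put $W(t)=W_{e^{A_0t}}$. By \eqref{eq.count}, there is $A_1$ with $\#W(t)\leq e^{A_1t}$. Let $b=(2A_1+2)/\alpha$ and
\[
Y_t=\{x\in X_0:\ d(x,W(t))\geq e^{-bt}\}.
\]
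The distance to the empty set is understood to be infinite.

\begin{lemma}\label{lem.Y}
There is an integer $A_2$ such that the following hold for all large $t$.
\begin{enumerate}
\item[(a)] If $x\in Y_t$ and $n\geq A_2t$, then $|P^nf(x)-m_0(f)|\leq e^{-t}\|f\|_{\Lip}$.
\item[(b)] We have $\Prob(w_nx\notin Y_t)\leq e^{-t}$ if $x\in Y_t$ and $n\geq A_2t$. The same holds if $d(x,W(t))\geq e^{-s}$ and $n\geq A_2s$, for some $s\geq0$.
\item[(c)] $m_0(X_0\setminus Y_t)\leq e^{-t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Theorem \ref{thm.BH} with $R=e^t$, and (c) is a volume count. For (b), suppose that $d(x,W(t))\geq e^{-s}$. Since $w_n$ permutes $W(t)$, Markov's inequality and \eqref{eq.twopoint} give
\[
\Prob(w_nx\notin Y_t)\leq e^{-\alpha bt}\sum_{y\in W(t)}\E\,d(w_nx,w_ny)^{-\alpha}\leq Ce^{-2t}\big(e^{\alpha s-cn}+1\big).
\]
It suffices to take $A_2\geq\alpha b/c$.
\end{proof}

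\section{Nilpotent covers: growth of stationary measures}\label{sec.growth}

The goal of this section is the following estimate. The region away from finite orbits is treated in \S\ref{sub.away} and their neighbourhoods in \S\ref{sub.near}.

\begin{proposition}\label{prop.growth}
Let $\nu$ be a $\mu$-stationary Radon measure with $\nu(\Xf)=0$. For every $\eps>0$ there is $C$ such that, for all $n\geq1$ and all large $t$,
\[
\nu(B_n)\leq Ce^{\eps n}\qquad\text{and}\qquad\nu\big(B_n\setminus\pi^{-1}Y_t\big)\leq Ce^{\eps n-t}.
\]
\end{proposition}

\subsection{Away from finite orbits: transport}\label{sub.away}
The group $D$ is a lattice in a simply connected nilpotent Lie group, whose Lie algebra we denote by $\mathfrak d$. Let $\ab:D\to\mathfrak d/[\mathfrak d,\mathfrak d]\simeq\R^d$ be the natural morphism. Its image is a lattice. Using a partition of unity, choose a smooth map $h:X\to\R^d$ with
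\[
h(x\gamma)=h(x)+\ab(\gamma)\qquad(\gamma\in D),
\]
and let $H\geq1$ be a Lipschitz constant for $h$. The displacement $\zeta(g,x)=h(gx)-h(x)$ depends only on $g$ and $\pi(x)$, and so defines a smooth cocycle $G\times X_0\to\R^d$.

\begin{lemma}\label{lem.block}
Let $t$ be a large integer and $N=t^{10}$. For every $x\in Y_t$ and every unit vector $\theta\in\R^d$,
\[
\Prob\big(\langle\theta,\zeta(w_N,x)\rangle\geq t^2\ \text{ and }\ w_Nx\in Y_t\big)\geq t^{-8}.
\]
\end{lemma}

\begin{proof}
\textbf{Martingale approximation.} The map $g\mapsto\int\zeta(g,x)\,dm_0(x)$ is a morphism $G\to\R^d$, hence trivial. So $\psi(x)=\E\,\zeta(g_1,x)$ has mean zero. By Lemma \ref{lem.Y}(a) and (c), $\|P^j\psi\|_{L^2(m_0)}\leq Ce^{-cj}$. Thus $\Psi_J=\sum_{j<J}P^j\psi$ converges in $L^2(m_0)$ to a function $\Psi$. Put
\[
\Delta_J(g,x)=\zeta(g,x)+\Psi_J(gx)-\Psi_J(x)-P^J\psi(x).
\]
Then $\E\,\Delta_J(g_1,x)=0$ for every $x$, and $\Delta_J$ converges in $L^2(\mu\otimes m_0)$ to $\Delta(g,x)=\zeta(g,x)+\Psi(gx)-\Psi(x)$.

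\textbf{Non-degeneracy.} Suppose that $\langle\theta,\Delta\rangle=0$ almost everywhere for some unit vector $\theta$. Then $F=\langle\theta,h+\Psi\circ\pi\rangle$ is a $\Gamma$-invariant function on $X$. Choose $s\in\R$ so that the character $\gamma\mapsto e^{is\langle\theta,\ab\gamma\rangle}$ of $\Lambda_0$ is non-trivial. The function $e^{isF}$ is a unit vector in the unitary representation of $G$ induced from this character, and it is fixed by the unbounded group $\Gamma$. By the Howe--Moore theorem it is fixed by $G$, hence constant. This contradicts the choice of $s$. By compactness of the sphere, there is $\sigma>0$ with $\|\langle\theta,\Delta\rangle\|_{L^2}\geq\sigma$ for all unit vectors $\theta$.

\textbf{Moments.} Take $J=\lfloor t/4L\rfloor$. We have $|\Psi_J|,|\Delta_J|\leq Ct$ and $\|P^j\psi\|_{\Lip}\leq Ce^{Lj}$. Hence, for large $t$, the functions
\[
|P^J\psi|\qquad\text{and}\qquad V(x)=\E\,\langle\theta,\Delta_J(g_1,x)\rangle^2
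\]
have Lipschitz norm at most $e^{t/2}$. Write $x_n=w_nx$. For $n\geq A_2t$, Lemma \ref{lem.Y}(a) gives $\E|P^J\psi(x_n)|\leq Ce^{-ct}$ and $\E V(x_n)\geq\sigma^2/2$. Let
\[
S=\langle\theta,\zeta(w_N,x)\rangle,\qquad Z=\sum_{n<N}\langle\theta,\Delta_J(g_{n+1},x_n)\rangle .
\]
By telescoping, $\E|S-Z|\leq Ct$. The sum $Z$ is a martingale with increments bounded by $Ct$, so
\[
\E Z=0,\qquad\E Z^2\geq\sigma^2N/4,\qquad\E Z^4\leq Ct^4N^2 .
\]
H\"older's inequality yields $\E|Z|\geq(\E Z^2)^{3/2}(\E Z^4)^{-1/2}\geq ct^3$. As $\E Z=0$, it follows that $\E\max(S,0)\geq ct^3$ for large $t$. Since $|S|\leq HLN$, we get $\Prob(S\geq t^2)\geq ct^{-7}$. We conclude by Lemma \ref{lem.Y}(b).
\end{proof}

The next lemma says that controlling $h$ along a whole path controls the endpoint in $X$, up to a sublinear error.

\begin{lemma}\label{lem.shadow}
Fix $\rho\geq1$. Let $(x_j)_{0\leq j\leq n}$ and $(z_j)_{0\leq j\leq n}$ be sequences in $X$ with steps of length at most $\rho$, such that $x_0=z_0$ and $|h(x_j)-h(z_j)|\leq\rho$ for all $j$. Then $d(x_n,z_n)=o(n)$ as $n\to\infty$, uniformly over such sequences.
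\end{lemma}

\begin{proof}
Up to enlarging $\rho$, we may suppose that $z_j=o\gamma_j$ and $x_j=o\gamma_j'$ with $\gamma_j,\gamma'_j\in D$ and $\gamma_0=\gamma_0'$. Below, all finite sets and constants depend only on $\rho$. The increments $s_j=\gamma_{j+1}\gamma_j^{-1}$ and $s_j'=\gamma'_{j+1}\gamma_j'^{-1}$ lie in a finite set. We can write $\gamma_j'\gamma_j^{-1}=b_jy_j$ with $b_j$ in a finite set, $y_j\in\ker\ab$ and $y_0=e$. Then
\[
y_{j+1}=r_j\,s_jy_js_j^{-1},\qquad\text{where }r_j=b_{j+1}^{-1}s_j'b_js_j^{-1}
\]
lies in a finite subset of $\ker\ab$.

Write $\mathfrak d=\mathfrak d_1\oplus\dots\oplus\mathfrak d_\ell$, where $\mathfrak d_i\oplus\dots\oplus\mathfrak d_\ell$ is the $i$-th term of the lower central series, and put $|v|_n=\sum_in^{-i}|v_i|$. We have $|[v,v']|_n\leq C|v|_n|v'|_n$ with $C$ independent of $n$. Moreover $|\log s_j|_n\leq C/n$ and $|\log r_j|_n\leq C/n^2$. By the Campbell--Hausdorff formula, as long as $|\log y_j|_n\leq1$,
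\[
|\log y_{j+1}|_n\leq(1+C/n)|\log y_j|_n+C/n^2 .
\]
For large $n$, induction gives $|\log y_n|_n\leq C/n$, that is, $|(\log y_n)_i|\leq Cn^{i-1}$. The word length of $\gamma\in D$ is at most $C(1+\max_i|(\log\gamma)_i|^{1/i})$ by \cite{Gui}. Hence $d(x_n,z_n)\leq Cn^{1-1/\ell}$.
\end{proof}

\begin{proposition}\label{prop.away}
Let $\nu$ be a $\mu$-stationary Radon measure. For every $\eps>0$ there are a finite $\Gamma$-invariant set $W\subset X_0$ and a constant $C$ such that
\[
\nu\{x\in B_n:\ d(\pi x,W)\geq e^{-n}\}\leq Ce^{\eps n}\qquad(n\geq1).
\]
\end{proposition}

\begin{proof}
Fix a large integer $t$ with $t^2\geq2H$, and put $N=t^{10}$, $\widetilde Y=\pi^{-1}Y_t$ and $\rho=(HLN)^2/t^2$.

\textbf{One move.} Let $x\in\widetilde Y$ and $p\in\R^d$ with $r=|p-h(x)|\geq\rho$. Apply Lemma \ref{lem.block} in the direction of $p-h(x)$. With probability at least $t^{-8}$, the point $x'=w_Nx$ lies in $\widetilde Y$ and satisfies
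\[
|p-h(x')|^2\leq r^2-2rt^2+(HLN)^2\leq r^2-rt^2 .
\]
So $|p-h(x')|\leq r-t^2/2$. We call this a successful move towards $p$.

\textbf{Following a path.} Let $x\in\widetilde Y\cap B_n$, and choose points $z_0=x,z_1,\dots,z_n=o$ at successive distances at most $1$. Put $x_0=x$. For $j=1,\dots,n$, set $x_j=x_{j-1}$ if $|h(z_j)-h(x_{j-1})|<\rho$. Otherwise, run the walk for $N$ more steps, ask for a successful move towards $h(z_j)$, and let $x_j$ be the point reached.

The distance to the current target starts at $0$. It increases by at most $H$ when $j$ increases, and it drops by at least $t^2/2\geq H$ with each successful move. Hence $|h(x_j)-h(z_j)|\leq\rho$ for all $j$, and at most $2Hn/t^2\leq n$ moves are needed. By the Markov property, they all succeed with probability at least $e^{-\eta n}$, where
\[
\eta=16Ht^{-2}\log t .
\]
In that case $x_n\in\widetilde Y\cap B_{\lfloor n/2\rfloor}$ by Lemma \ref{lem.shadow}, provided that $n$ exceeds some $n_0=n_0(t)$.

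\textbf{Using stationarity.} We repeat the procedure until $B_{n_0}$ is reached. Thus the walk started at any point of $\widetilde Y\cap B_n$ visits $B_{n_0}$ within $2Nn$ steps with probability at least $e^{-2\eta n}$. Integrating $\sum_{k=0}^{2Nn}P^k\mathbf 1_{B_{n_0}}$ against $\nu$, we get
\[
\nu(\widetilde Y\cap B_n)\leq(2Nn+1)\,e^{2\eta n}\,\nu(B_{n_0}).
\]
Finally, let $x\in B_n$ with $d(\pi x,W(t))\geq e^{-n}$. By Lemma \ref{lem.Y}(b), the point $w_{A_2n}x$ lies in $\widetilde Y\cap B_{(A_2L+1)n}$ with probability at least $1/2$. So the set of such $x$ has measure at most $2\nu(\widetilde Y\cap B_{(A_2L+1)n})$. We take $W=W(t)$ with $t$ so large that $2\eta(A_2L+1)<\eps$.
\end{proof}

\subsection{Near finite orbits: the exchange argument}\label{sub.near}
In this part, $O\subset X_0$ is a finite $\Gamma$-orbit and $\tO=\pi^{-1}O$. The group $\Gamma$ acts on $\tO$ and commutes with $D$, which acts freely with $\#O$ orbits. Hence $\Gamma$ acts through a finitely generated subgroup of $D^O\rtimes\operatorname{Sym}(O)$. This subgroup is virtually nilpotent, so it has polynomial growth.

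\begin{lemma}\label{lem.words}
For every $T>1$ there are two words $p,q$ of the same length which act identically on $\tO$ and satisfy $\|p\|\geq T\|q\|$.
\end{lemma}

\begin{proof}
We use the following standard facts, for which see \cite[Chapter 6]{BQbook}. Since $G$ has rank one, it has a non-trivial proximal irreducible representation $V$ with a norm such that $\|g\|_V=\|g\|^\chi$ for some $\chi>0$. The semigroup generated by $\supp\mu$ is Zariski-dense. It contains an element $a$ that is proximal on $V$, and, by ping-pong, a free subsemigroup on two generators.

Words of length $n$ therefore represent exponentially many elements of $G$ modulo its centre, but only polynomially many permutations of $\tO$. So there are words $p_0,q_0$ of the same length which act identically on $\tO$ and satisfy $p_0\neq\pm q_0$ in $\operatorname{End}(V)$.

Let $\lambda$ be the top eigenvalue of $a$. Then $\lambda^{-j}a^j$ converges to a rank one operator $\varphi(\cdot)v$. By irreducibility, neither of the two functions $(g,g')\mapsto\varphi(g(p_0\pm q_0)g'v)$ vanishes identically on $G\times G$. As $G$ is connected, neither does their product. By Zariski-density, there are words $g,g'$ with
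\[
|\varphi(gp_0g'v)|\neq|\varphi(gq_0g'v)| .
\]
These numbers are the limits of the spectral radii of $\lambda^{-j}a^jgp_0g'$ and $\lambda^{-j}a^jgq_0g'$. For large $j$, the words $a^jgp_0g'$ and $a^jgq_0g'$ thus have different spectral radii on $V$. We take for $p,q$ the same high power of these two words, in a suitable order.
\end{proof}

\begin{lemma}[Exchange]\label{lem.exchange}
For every $\eta\in(0,1)$ there are $C,c>0$, depending on $O$ and $\eta$, such that for all $n\geq1$, $y,y'\in\tO$, $v\in\g$ and $r>0$,
\[
\Prob\big(w_ny=y',\ |\Ad(w_n)v|\leq r\big)\leq4\,\Prob\big(w_ny=y',\ |\Ad(w_n)v|\leq\eta r\big)+Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
We may suppose $v\neq0$. Put $c_1=c_0e^{-Lj_0}$, with $c_0,j_0$ as in Lemma \ref{lem.coeff}. Take $p,q$ from Lemma \ref{lem.words}, with $T$ large in terms of $\eta$ and $c_1$, and let $\ell$ be their length. Write $p=k_1a_\tau k_2$ with $k_1,k_2\in K$ and $\tau\geq0$. Since $\|p\|\geq T$, we may suppose that $e^{-\tau}\leq c_1^2/2$.

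Let $\g^+$ be the top eigenspace of $\Ad a_1$ and $\Pi$ the orthogonal projection onto it. Then
\begin{equation}\label{eq.top}
\big\|\Ad a_\tau-\|p\|\,\Pi\big\|\leq e^{-\tau}\|p\| .
\end{equation}
Moreover, the restriction of $\Ad g$ to $\g^+$ is a similarity for every $g\in G$, because $G=KAU$ and $U$ acts trivially on $\g^+$. Fix unit vectors $\xi\in\Ad(k_1)\g^+$ and $\varphi\in\Ad(k_2)^{-1}\g^+$.

\textbf{Good positions.} Cut the last letters of the word $w_n$ into $J=\lfloor n/(\ell+2j_0)\rfloor$ consecutive segments of length $\ell+2j_0$. The $i$-th segment consists of a middle word $\omega_i$ of length $\ell$, with $j_0$ letters on each side. Write $w_n=w_i''\omega_iw_i'$ and $v_i=\Ad(w'_i)v$. Consider the events
\[
\mathcal A_i:\ |\langle\varphi,v_i\rangle|\geq c_1|v_i|,\qquad\qquad\mathcal B_i:\ |\Ad(w_i'')\xi|\geq c_1\|w_i''\| .
\]
Neither involves $\omega_i$. By Lemma \ref{lem.coeff}, the event $\mathcal A_i$ has probability at least $9/10$ given all letters before the $i$-th segment. Similarly, $\mathcal B_i$ has probability at least $9/10$ given all letters after it. To see this, let $g$ be the product of these later letters, and apply the lemma to $\xi$ and a unit vector $\varphi'$ with $|\Ad(g)z|\geq\|g\|\,|\langle\varphi',z\rangle|$ for all $z\in\g$.

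Let $\mu_p$ and $\mu_q$ be the probabilities of the words $p$ and $q$. We apply the Azuma--Hoeffding inequality, forwards in time for the $\mathcal A_i$ and backwards for the $\mathcal B_i$. Outside an event $\mathcal E$ of probability at most $Ce^{-cn}$, the following hold:
\begin{itemize}
\item at least $0.9\mu_pJ$ indices have $\omega_i=p$;
\item among these, $\mathcal A_i$ fails at most $0.2\mu_pJ$ times, and so does $\mathcal B_i$;
\item at most $2\mu_qJ-1$ indices have $\omega_i=q$.
\end{itemize}
Call $i$ \emph{good} if $\omega_i=p$ and both $\mathcal A_i$ and $\mathcal B_i$ hold. Outside $\mathcal E$ there are at least $\mu_pJ/2$ good indices.

\textbf{Exchanging one word.} Let $i$ be good. We have $|\Pi\Ad(k_2)v_i|\geq c_1|v_i|$, and the similarity $\Ad(w_i''k_1)|_{\g^+}$ has ratio at least $c_1\|w_i''\|$. By \eqref{eq.top},
\[
|\Ad(w_i''\,p)v_i|\geq\tfrac12c_1^2\,\|w_i''\|\,\|p\|\,|v_i|,\qquad\text{whereas}\qquad|\Ad(w_i''\,q)v_i|\leq\|w_i''\|\,\|q\|\,|v_i| .
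\]
So replacing $\omega_i=p$ by $q$ multiplies $|\Ad(w_n)v|$ by at most $2/(c_1^2T)\leq\eta$. It does not change $w_ny$.

\textbf{Counting.} Let $E$ be the event on the left side of the lemma with $\mathcal E$ removed, and $E'$ the event on the right side. Each word of $E$ gives at least $\mu_pJ/2$ words of $E'$, each with probability $\mu_q/\mu_p$ times its own. A word obtained in this way has at most $2\mu_qJ$ indices with $\omega_i=q$, so it is obtained at most that many times. Therefore
\[
\Prob(E)\cdot\frac{\mu_pJ}{2}\cdot\frac{\mu_q}{\mu_p}\leq2\mu_qJ\,\Prob(E'),
\]
which is the required bound.
\end{proof}

From now on, $\nu$ is a stationary Radon measure with $\nu(\Xf)=0$. Fix $r_0\in(0,1)$ so small that, for every $x\in X_0$, the map $v\mapsto\exp(v)x$ is injective on $\{|v|\leq r_0\}$, covers the ball of radius $r_0/2$ about $x$, and satisfies
\[
|v|/2\leq d(\exp(v)x,x)\leq|v| .
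\]
For $y\in X$, let $\nu_y$ be the pull-back of $\nu$ to $\{|v|\leq r_0\}$ by $v\mapsto\exp(v)y$. In these coordinates, $g\in\Gamma$ acts by $(y,v)\mapsto(gy,\Ad(g)v)$. The next lemma shows that no mass emerges from arbitrarily small neighbourhoods of $\tO$.

\begin{lemma}\label{lem.deep}
For every $\beta>0$ and $y'\in\tO$, the quantity
\[
I_n=\sum_{y\in\tO}\int_{|v|\leq e^{-\beta n}}\Prob\big(w_ny=y',\ |\Ad(w_n)v|\leq r_0\big)\,d\nu_y(v)
\]
tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. Only points $y$ with $d(y,y')\leq Ln$ contribute. If $|v|\leq\eta r_0e^{-Ln}$, then $|\Ad(w_n)v|\leq\eta r_0$ automatically. For the other $v$ we use Lemma \ref{lem.exchange}. By stationarity,
\[
\sum_{y\in\tO}\int\Prob\big(w_ny=y',\ |\Ad(w_n)v|\leq\eta r_0\big)\,d\nu_y(v)\leq\nu_{y'}\{|v|\leq\eta r_0\}.
\]
Hence
\[
I_n\leq4\nu_{y'}\{|v|\leq\eta r_0\}+Ce^{-cn}\sum_{y\in\tO,\ d(y,y')\leq Ln}\nu_y\{\eta r_0e^{-Ln}\leq|v|\leq e^{-\beta n}\}.
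\]
Let $W\subset X_0$ be any finite set. For large $n$, the shells in the last sum are disjoint, lie in $B_{(L+1)n}$, and project at distance at least $e^{-(L+1)n}$ from $W$. By Proposition \ref{prop.away}, the sum is $O(e^{\eps n})$ for every $\eps>0$. So
\[
\limsup_n I_n\leq4\nu_{y'}\{|v|\leq\eta r_0\}.
\]
As $\eta\to0$, the right side tends to $4\nu(\{y'\})=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.growth}]
Put $\eps_0=\kappa/(4L+4)$, with $\kappa$ as in \eqref{eq.expand}. We may suppose that $\eps\leq\eps_0$.

\begin{claim}\label{claim}
Let $0<\delta\leq r\leq e^{-L}r_0$, and suppose that
\begin{equation}\label{eq.hyp}
\sum_{y\in\tO\cap B_n}\nu_y\{e^{-n}\leq|v|\leq r\}=O(e^{\eps_0n}).
\end{equation}
Then for every $y'\in\tO$, with the constant $C$ of \eqref{eq.expand},
\[
\nu_{y'}\{|v|\leq\delta\}\leq C\Big(\frac\delta r\Big)^\alpha\sum_{k\geq1}e^{-\kappa k}\sum_{y\in\tO,\ d(y,y')\leq Lk}\nu_y\{r<|v|\leq e^Lr\}.
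\]
\end{claim}

\begin{proof}
Let
\[
M_k=\sum_{y\in\tO}\int\Prob\Big(w_ky=y',\ |\Ad(w_k)v|\leq\delta,\ \max_{0\leq j\leq k}|\Ad(w_j)v|\leq r\Big)\,d\nu_y(v),
\]
so that $M_0=\nu_{y'}\{|v|\leq\delta\}$. Using stationarity, we go back one more step in time. The new initial vector has norm either at most $r$ or in $(r,e^Lr]$. Therefore
\[
M_{k-1}\leq M_k+\sum_{y\in\tO}\int_{r<|v|\leq e^Lr}\Prob\big(w_ky=y',\ |\Ad(w_k)v|\leq\delta\big)\,d\nu_y(v).
\]
By \eqref{eq.expand}, we have $\Prob(|\Ad(w_k)v|\leq\delta)\leq Ce^{-\kappa k}(\delta/|v|)^\alpha$. So it remains to show that $M_k\to0$.

Take $\beta=\min\{1,\kappa/2\alpha\}$. Vectors with $|v|\leq e^{-\beta k}$ contribute at most $I_k$, which tends to $0$ by Lemma \ref{lem.deep}. By \eqref{eq.expand} and \eqref{eq.hyp}, the others contribute $O(e^{-\kappa k/2}e^{\eps_0(L+1)k})=O(e^{-\kappa k/4})$.
\end{proof}

\textbf{Total mass.} Let $W$ be given by Proposition \ref{prop.away}. Choose $r\leq e^{-L}r_0$ so small that distinct points of $W$ are at distance more than $4e^Lr$. For $y\in\pi^{-1}W\cap B_n$, the shells $\{\exp(v)y:\ e^{-n}\leq|v|\leq e^Lr\}$ are disjoint, lie in $B_{n+1}$, and project at distance at least $e^{-n-1}$ from $W$. So their total measure is $O(e^{\eps n})$. Hence Claim \ref{claim} applies to every orbit $O\subset W$. With $\delta=r$, it gives
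\[
\nu_{y'}\{|v|\leq r\}\leq C\sum_{k\geq1}e^{-\kappa k}e^{\eps(d(o,y')+Lk)}\leq Ce^{\eps d(o,y')}\qquad(y'\in\pi^{-1}W).
\]
The ball $B_{n+1}$ contains polynomially many such points $y'$. The part of $B_n$ not covered by these neighbourhoods projects at distance at least $r/2$ from $W$, so it is controlled by Proposition \ref{prop.away}. Thus $\nu(B_n)=O(e^{2\eps n})$. As $\eps$ is arbitrary, the first assertion follows.

\textbf{Small neighbourhoods.} Now take $r=e^{-L}r_0$ and any finite orbit $O$. A point of $X$ lies in at most $\#O$ of the sets $\{\exp(v)y:|v|\leq r_0\}$ with $y\in\tO$. So \eqref{eq.hyp} holds by the first assertion, and Claim \ref{claim} gives
\[
\nu_{y'}\{|v|\leq\delta\}\leq C\,\#O\;\delta^\alpha e^{\eps d(o,y')}\qquad(y'\in\tO,\ \delta\leq r),
\]
with $C$ independent of $O$. We take $\delta=2e^{-bt}$ and sum over $y'\in\pi^{-1}W(t)\cap B_{n+1}$. The number of these points is at most $\#W(t)$ times a polynomial in $n$. We obtain
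\[
\nu\big(B_n\setminus\pi^{-1}Y_t\big)\leq C\,(\#W(t))^2e^{-\alpha bt}e^{2\eps n}\leq Ce^{2\eps n-2t},
\]
which proves the second assertion.
\end{proof}

\section{Nilpotent covers: measure classification}\label{sec.class}

In \S\ref{sub.horo} we write a stationary measure as an average of horospherically invariant measures, and in \S\ref{sub.haar} we identify these. The results of the introduction are deduced in \S\ref{sub.end}.

\subsection{Horospherical invariance}\label{sub.horo}
For a function $f$ on $X$, write $(gf)(x)=f(g^{-1}x)$. For each $g\in G$, fix a decomposition $g=k(g)a_{\tau(g)}k'(g)$ with $k(g),k'(g)\in K$ and $\tau(g)\geq0$.

\begin{lemma}[Almost orthogonality]\label{lem.orth}
Let $f\in C_c^\infty(X)$ and $u\in U$. Put $f_1=f-uf$, and $\phi_g=g^{-1}k(g)f_1$ for $g\in\Gamma$. If $\tilde w_n$ is an independent copy of $w_n$, then
\[
\E\,\big|\langle\phi_{w_n},\phi_{\tilde w_n}\rangle_{L^2(m_X)}\big|\leq Ce^{-cn}.
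\]
\end{lemma}

\begin{proof}
Write $\tau=\tau(w_n)$ and $\tilde\tau=\tau(\tilde w_n)$. The scalar product equals $\langle g^{-1}f_1,f_1\rangle$, where
\[
g=k(w_n)^{-1}w_n\tilde w_n^{-1}k(\tilde w_n)\in a_\tau Ka_{-\tilde\tau}.
\]
Let $s=\tau(g)$. There is a unit vector $v$, depending only on $\tilde w_n$, with $\|w_n\tilde w_n^{-1}\|\geq|\Ad(w_n)v|\,\|\tilde w_n\|$. By \eqref{eq.expand}, we have $s-\tilde\tau\geq cn$ outside an event of probability at most $Ce^{-cn}$. The scalar product is bounded, so we may discard this event.

In $G/K$, the triangle with vertices $K$, $a_\tau K$ and $gK$ has sides $\tau$ and $s$ at the vertex $K$, and opposite side $\tilde\tau$. In particular $\tau\geq s-\tilde\tau\geq cn$. Since the curvature is at most $-1$, the angle at $K$ is $O(e^{-(\tau+s-\tilde\tau)/2})=O(e^{-cn})$. The unit sphere at $K$ is $K/M$, so we can write $g=k_1a_sk_2$ with $k_1,k_2\in K$ and $d(k_1,e)=O(e^{-cn})$. Therefore
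\[
\langle g^{-1}f_1,f_1\rangle=\langle a_{-s}k_1^{-1}f_1,k_2f_1\rangle=\langle a_{-s}f_1,k_2f_1\rangle+O(e^{-cn}).
\]
The element $u'=a_{-s}ua_s$ satisfies $d(u',e)=O(e^{-s})$, and $a_{-s}f_1=a_{-s}f-u'a_{-s}f$. Hence
\[
\langle a_{-s}f_1,k_2f_1\rangle=\langle a_{-s}f,\ k_2f_1-u'^{-1}k_2f_1\rangle=O(e^{-s}).
\]
As $s\geq cn$, the lemma follows.
\end{proof}

The next lemma lets us pass from $m_X$ to the possibly singular measure $\nu$.

\begin{lemma}\label{lem.transfer}
Let $\nu$ be a stationary Radon measure with $\nu(\Xf)=0$, and let $C_1,c_2>0$. Suppose that the functions $\Phi_n$ are supported in $B_{C_1n}$ and satisfy
\[
\|\Phi_n\|_\infty\leq C_1,\qquad\|\Phi_n\|_{\Lip}\leq e^{C_1n},\qquad\|\Phi_n\|_{L^2(m_X)}\leq C_1e^{-c_2n}.
\]
Then $\nu(|\Phi_n|)\to0$.
\end{lemma}

\begin{proof}
Define $F_n$ on $X_0$ by $F_n(\pi x)=\sum_{\gamma\in D}|\Phi_n(x\gamma)|$. By polynomial growth and the Cauchy--Schwarz inequality, we have $m_0(F_n)\leq e^{-c_2n/2}$ and $\|F_n\|_{\Lip}\leq e^{(C_1+1)n}$ for large $n$.

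Put $t=(C_1+2)n$ and $j=\lceil A_2t\rceil$. The function $P^j|\Phi_n|$ is supported in a ball $B_{Cn}$, and it is bounded both by $C_1$ and by $(P^jF_n)\circ\pi$. By Lemma \ref{lem.Y}(a), it is at most $e^{-c_2n/2}+e^{-n}$ on $\pi^{-1}Y_t$. Hence
\[
\nu(|\Phi_n|)=\nu(P^j|\Phi_n|)\leq(e^{-c_2n/2}+e^{-n})\,\nu(B_{Cn})+C_1\,\nu\big(B_{Cn}\setminus\pi^{-1}Y_t\big).
\]
This tends to $0$ by Proposition \ref{prop.growth}.
\end{proof}

\begin{proposition}\label{prop.horo}
Let $\nu$ be a stationary Radon measure with $\nu(\Xf)=0$. Then $\nu$ is the image under $(k,x)\mapsto kx$ of a Radon measure $\lambda$ on $K\times X$ which is invariant under the action of $U$ on the second factor.
\end{proposition}

\begin{proof}
Let
\[
\lambda_n=\E\big[\delta_{k(w_n)}\otimes(k(w_n)^{-1}w_n)_*\nu\big].
\]
By stationarity, the image of $\lambda_n$ under $(k,x)\mapsto kx$ is $\nu$. This map is proper. So a subsequence of $(\lambda_n)$ converges vaguely to a Radon measure $\lambda$, whose image is again $\nu$.

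Let $\chi\in C(K)$, $f\in C_c^\infty(X)$ and $u\in U$. In the notation of Lemma \ref{lem.orth},
\[
\lambda_n\big(\chi\otimes(f-uf)\big)=\nu(\Phi_n),\qquad\text{where }\Phi_n=\E\big[\chi(k(w_n))\,\phi_{w_n}\big].
\]
The functions $\Phi_n$ are uniformly bounded, supported in $B_{Ln+C}$, and have Lipschitz norm at most $Ce^{Ln}$. By Lemma \ref{lem.orth}, $\|\Phi_n\|_{L^2}^2\leq Ce^{-cn}$. Lemma \ref{lem.transfer} now gives $\lambda(\chi\otimes(f-uf))=0$.
\end{proof}

\subsection{Horospherical measures of subexponential growth}\label{sub.haar}
The manifold $K\backslash X$ is a regular cover of the closed negatively curved manifold $K\backslash X_0$, and $M\backslash X$ is its unit tangent bundle. Put $Q=MAU$. We use three known results.
\begin{enumerate}
\item[(H1)] (Ledrappier \cite{Led}; see also \cite{LL}.) Every $MU$-invariant ergodic Radon measure on $X$ is quasi-invariant under $A$.
\item[(H2)] For a $Q$-invariant Radon measure $m$ on $X$, the average $\int_Kk_*m\,dk$ has a density with respect to $m_X$ which is a harmonic function on $K\backslash X$. This is a bijection onto the non-negative harmonic functions, and it sends $m_X$ to $1$.
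\item[(H3)] (Lyons--Sullivan \cite[Theorem 1]{LS}.) If $D$ is nilpotent, then positive harmonic functions on $K\backslash X$ are constant.
\end{enumerate}
Statement (H2) holds for any deck group and is the Poisson representation of positive harmonic functions, see \cite{Sul}. Indeed, the lift of $m$ to $G=QK$ is the product of a left Haar measure on $Q$ with a measure on the boundary $Q\backslash G$, and the density in question is the Poisson integral of the latter.

We say that $m$ has \emph{subexponential growth} if $m(B_n)=O(e^{\eps n})$ for every $\eps>0$.

\begin{proposition}\label{prop.haar}
Every $U$-invariant Radon measure $m$ on $X$ of subexponential growth is a multiple of $m_X$.
\end{proposition}

\begin{proof}
\textbf{The $MU$-invariant case.} Subexponential growth means that $e^{-d(o,\cdot)/j}$ is integrable for every integer $j\geq1$, so it passes to almost every ergodic component. We may thus suppose that $m$ is non-zero and $MU$-ergodic. By (H1) and ergodicity, $(a_t)_*m=e^{\beta t}m$ for some $\beta\in\R$. Choose $j$ with $m(B_j)>0$. Then
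\[
e^{\beta t}m(B_j)=m(a_{-t}B_j)\leq m(B_{j+C|t|})\qquad(t\in\R),
\]
which forces $\beta=0$. So $m$ is $Q$-invariant, and (H2) and (H3) show that it is a multiple of $m_X$.

\textbf{Bounded $U$-invariant functions are $M$-invariant.} We use a rescaling argument in the manner of \cite{LL}. View such a function $F$ as a right $\Lambda$-invariant function on $G$. For $g\in G$, put $F_t(g')=F(a_tg'a_{-t}g)$. On the conull set $U\cdot MA\cdot U^-$ we have
\[
F_t(u\ell u^-)=F(\ell\,a_tu^-a_{-t}\,g).
\]
Apply Lebesgue's differentiation theorem on $U^-$ to functions with values in $L^1_{\mathrm{loc}}(MA)$. For almost every $g$, it shows that $F_t$ converges in $L^1_{\mathrm{loc}}(G)$, as $t\to+\infty$, to the function $F_\infty(u\ell u^-)=F(\ell g)$.

Write $a_{-t}g\in b_t\Lambda_0$ with $b_t$ bounded, and let $b_\infty$ be a limit point of $(b_t)$. Since $\Lambda$ is normal in $\Lambda_0$, the function $F_t$ is right invariant under $b_t\Lambda b_t^{-1}$. Hence $F_\infty$ is right invariant under $b_\infty\Lambda b_\infty^{-1}$, and also under $U^-$. The group $\Lambda$ is an infinite normal subgroup of a lattice, so it is Zariski-dense. The Lie algebra of the stabilizer of $F_\infty$ is therefore a non-zero ideal of $\g$, and $F_\infty$ is constant. Thus, for almost every $g$, the function $\ell\mapsto F(\ell g)$ is essentially constant on $MA$.

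\textbf{The general case.} For a continuous function $\chi\geq0$ on $M$, the measure $m_\chi=\int_M\chi(\ell)\,\ell_*m\,d\ell$ is $U$-invariant and has subexponential growth. By the first step, $\int_M\ell_*m\,d\ell$ is a multiple of $m_X$. So $m_\chi$ has a bounded $U$-invariant density with respect to $m_X$. By the second step, $m_\chi$ is $M$-invariant, and by the first step it is a multiple of $m_X$. We conclude by letting $\chi$ run through an approximate identity.
\end{proof}

\subsection{Proofs of the main results}\label{sub.end}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By \S\ref{sub.setting}, we may suppose that $\nu(\Xf)=0$. Let $\lambda$ be given by Proposition \ref{prop.horo}. For a Borel set $E\subset K$, the measure $\lambda(E\times\cdot)$ on $X$ is $U$-invariant. Since $\lambda(E\times B_n)\leq\nu(B_{n+C})$, it has subexponential growth by Proposition \ref{prop.growth}. By Proposition \ref{prop.haar}, it is a multiple of $m_X$. Hence $\lambda$ is the product of a finite measure on $K$ with $m_X$, and its image $\nu$ is a multiple of $m_X$.
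\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.stiff}]
In case (1), the set $\Xf$ is empty. For (2), let $\nu$ be stationary and $y\in\Xf$. As in \S\ref{sub.near}, the group $\Gamma$ acts on $\Gamma y$ through a quotient of polynomial growth. On this quotient, $\gamma\mapsto\nu(\{\gamma y\})$ is a non-negative harmonic function for a symmetric, finitely supported, generating measure. It is constant by the Harnack inequality of Hebisch--Saloff-Coste \cite{HSC}. So the restriction of $\nu$ to $\Gamma y$ is a multiple of the counting measure.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sharp}]
By \cite[Theorem 1.1]{Pol}, a normal cover of a closed manifold with exponential volume growth carries a non-constant positive harmonic function. By (H2), there is then a $Q$-invariant Radon measure $m$ on $X$ which is not a multiple of $m_X$. For $\xi=gQ\in G/Q$, put $m_\xi=g_*m$. The map $\xi\mapsto m_\xi$ is equivariant and vaguely continuous.

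Let $\nu_F$ be the $\mu$-stationary probability measure on $G/Q$. Then $\nu=\int m_\xi\,d\nu_F(\xi)$ is a non-atomic stationary Radon measure on $X$. Almost surely, $(g_1\cdots g_n)_*\nu_F$ converges to a Dirac mass $\delta_\xi$, see \cite{BQbook}. Hence $(g_1\cdots g_n)_*\nu$ converges to $m_\xi$. If $\nu$ were a multiple of $m_X$, then so would be $m_\xi$, and therefore $m$. This proves the first assertion.

The second follows from Theorem \ref{thm.main}, since by the theorems of Tits and Milnor--Wolf a finitely generated linear or solvable group is either virtually nilpotent or of exponential growth.
\end{proof}

\end{document}
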